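\documentclass{amsart}

\usepackage{amsthm,amsmath,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\D}{\mathscr D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\al}{\alpha}
\newcommand{\av}[1]{\langle #1\rangle}
\allowdisplaybreaks

\begin{document}

\title[Multi-parameter fractional integrals]{Two-weight inequalities for multi-parameter fractional integral operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we study two-weight inequalities for fractional integrals with product kernels, in any number of parameters and with no product structure on the weights. For $p<q$ we characterize the admissible pairs of measures by a Muckenhoupt condition with tails. For $p=q$ we prove the Orlicz bump theorem with the optimal condition on the Young functions. It follows from a pointwise sparse bound over rectangles, which also gives control by the strong fractional maximal function. As a consequence of the characterization we find the sharp dependence on the $A_{p,q}$ constant: it is the one-parameter power times a logarithm.
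\end{abstract}

\maketitle

\section{Introduction}

Write $\R^d=\R^{d_1}\times\dots\times\R^{d_n}$. Our subject is the $n$-parameter fractional integral
$$
I_\al f(x)=\int_{\R^d}K(x,y)f(y)\,dy,\qquad K(x,y)=\prod_{i=1}^n|x_i-y_i|^{\al_i-d_i},\qquad 0<\al_i<d_i .
$$
The two-weight problem asks for which measures $\sigma$ and $\omega$ one has
\begin{equation}\label{main}
\|I_\al(f\sigma)\|_{L^q(\omega)}\leqslant \cN\,\|f\|_{L^p(\sigma)},\qquad f\geqslant0,
\end{equation}
where $1<p\leqslant q<\infty$. We reserve $\cN$ for the best constant.

The case $n=1$ is well understood. Sawyer \cite{Saw} characterized \eqref{main} by testing conditions. For $p<q$, Gabidzashvili and Kokilashvili \cite{GK} and Sawyer and Wheeden \cite{SWh} gave explicit characterizations by Muckenhoupt conditions with tails. For $p=q$ the standard explicit criterion is the Orlicz bump theorem of P\'erez \cite{Per}, which refines the power bumps of Fefferman and Phong. The one-weight inequality and the control of $I_\al$ by the fractional maximal function are due to Muckenhoupt and Wheeden \cite{MW}, and the sharp one-weight constant to Lacey, Moen, P\'erez and Torres \cite{LMPT}.

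Much less is known when $n\geqslant2$. There are characterizations when one of the two measures is a product; see \cite{KMP}, and see \cite{MPVZ,PP} for the related $L^2$ embeddings on products of trees. Sawyer and Wang \cite{SW1} extended the one-weight theorem by iteration and showed that the rectangle $A_{p,q}$ condition does not suffice for two weights. For $p<q$ it does suffice for doubling weights, by Tanaka and Yabuta \cite{TY}, and for reverse doubling weights or after a power bump, by Sawyer and Wang \cite{SW2}. Power bumps for $p=q$ are the subject of a preprint of Sun and Wang \cite{SunW}. To our knowledge, no characterization for general pairs was known for any $1<p\leqslant q<\infty$, and P\'erez's theorem had no multi-parameter version on the diagonal. A basic obstacle is that maximal rectangles overlap. Indeed, sparse domination is false for the strong maximal function \cite{BCOR}.

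We start from the method that Hoang and Moen \cite{HM} used for bilinear fractional integrals, which has its roots in \cite{SWh,Per}. They discretize the operator and attach every cube to a stopping cube. The positive power of the side length lets them sum all the cubes under a stopping cube as a geometric series, and H\"older's inequality, for Orlicz averages and for sequences, then separates the functions from the weights. We observe that only half of the geometric gain is needed for this summation. If the other half is built into the stopping rule, then the stopping rectangles are sparse in any number of parameters. This yields the bump theorem for $p=q$. When $p<q$ there is a second geometric gain, because the exponents in the discrete H\"older inequality satisfy $\frac1p+\frac1{q'}>1$. We extract it with the argument of Christ and Kiselev \cite{CK}, applied repeatedly until the kernel has rank one. This solves the two-weight problem for $p<q$.

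\section{Main Results}

A \emph{rectangle} is a product $R=R_1\times\dots\times R_n$ of cubes $R_i\subset\R^{d_i}$ with sides parallel to the axes. We write
$$
\ell(R)^\al=\prod_{i=1}^n\ell(R_i)^{\al_i},\qquad \av{f}_R=\frac1{|R|}\int_Rf .
$$
A weight is a non-negative locally integrable function, which we identify with the measure it defines. The earlier result closest to ours is the following.

\begin{theorem}[\cite{SW2}]
Suppose $n=2$, $1<p<q<\infty$ and $r>1$. Then \eqref{main} holds for all weights such that
$$
\sup_R\ \ell(R)^\al|R|^{\frac1q-\frac1p}\av{\omega^r}_R^{\frac1{qr}}\av{\sigma^r}_R^{\frac1{p'r}}<\infty .
$$
\end{theorem}

We replace this sufficient condition by one that is also necessary. For a rectangle $R$ with center $z$, put
$$
s_R(x)=\prod_{i=1}^n\Bigl(1+\frac{|x_i-z_i|}{\ell(R_i)}\Bigr)^{\al_i-d_i}.
$$
The next quantity is the product form of the condition in \cite{SWh}; see also \cite{SW1}.

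\begin{theorem}\label{thmA}
Suppose $1<p<q<\infty$, and let $\sigma,\omega$ be locally finite Borel measures on $\R^d$. Then \eqref{main} holds if and only if
$$
\cT=\sup_R\ \frac{\ell(R)^\al}{|R|}\Bigl(\int_{\R^d} s_R^{\,q}\,d\omega\Bigr)^{\frac1q}\Bigl(\int_{\R^d} s_R^{\,p'}\,d\sigma\Bigr)^{\frac1{p'}}<\infty .
$$
More precisely, $\cT\leqslant\cN\leqslant4^d\bigl(1-2^{\frac1q-\frac1p}\bigr)^{-d-n}\,\cT$.
\end{theorem}

On the diagonal we use the class $B_p^*$ of Liu and Luque \cite{LL}. It consists of the Young functions $\Phi$ with
$$
\int_1^\infty\frac{\Phi(t)\log(e+\Phi(t))^{n-1}}{t^{p+1}}\,dt<\infty .
$$

\begin{theorem}\label{thmB}
Suppose $1<p=q<\infty$, let $\psi,\phi$ be Young functions, and for weights $\omega,\sigma$ set
$$
\mathcal B=\sup_R\ \ell(R)^\al\,\bigl\|\omega^{\frac1p}\bigr\|_{\psi,R}\,\bigl\|\sigma^{\frac1{p'}}\bigr\|_{\phi,R}.
$$
\begin{enumerate}
\item[(a)] If $\bar\psi\in B^*_{p'}$ and $\bar\phi\in B_p^*$, then $\cN\lesssim\mathcal B$.
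\item[(b)] Let $\theta=\max_i\al_i/d_i$. If $\bar\psi\notin B^*_{p'}$ and $t^{-\theta}\psi^{-1}(t)$ is almost increasing on $[1,\infty)$, then there are weights with $\mathcal B<\infty$ and $\cN=\infty$. The same is true if $\bar\phi\notin B_p^*$ and $t^{-\theta}\phi^{-1}(t)$ is almost increasing on $[1,\infty)$.
\end{enumerate}
\end{theorem}

For example, part (a) applies for every $\delta>0$ to
\begin{equation}\label{logs}
\psi(t)=t^p\log(e+t)^{n(p-1)+\delta},\qquad \phi(t)=t^{p'}\log(e+t)^{n(p'-1)+\delta}.
\end{equation}
By part (b), $\delta=0$ is not allowed in $\psi$ when $\theta<1/p$, nor in $\phi$ when $\theta<1/p'$. We stress that Theorem \ref{thmB} identifies the admissible bumps. We do not characterize all pairs of weights when $p=q$.

Behind Theorem \ref{thmB} is a pointwise estimate. A countable family $\cS$ of rectangles is \emph{$\eta$-sparse} if there are pairwise disjoint measurable sets $E_R\subset R$, $R\in\cS$, with $|E_R|\geqslant\eta|R|$.

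\begin{theorem}\label{thmC}
There are $C,\eta>0$, depending only on the $\al_i$ and $d_i$, with the following property. For every non-negative $f\in L^1(\R^d)$ there are $\eta$-sparse families $\cS^t$, $t\in\{0,1/3\}^d$, such that
$$
I_\al f\leqslant C\sum_t\sum_{R\in\cS^t}\ell(R)^\al\av f_R\,\chi_R .
$$
\end{theorem}

This also extends the Muckenhoupt--Wheeden inequality to $n$ parameters. Let $M_\al f(x)=\sup_{R\ni x}\ell(R)^\al\av{|f|}_R$, and let $A_\infty^*$ be the $A_\infty$ class for rectangles.

\begin{theorem}\label{thmD}
If $0<r<\infty$ and $w\in A^*_\infty$, then $\|I_\al f\|_{L^r(w)}\lesssim\|M_\al f\|_{L^r(w)}$ for all $f\geqslant0$.
\end{theorem}

Our last theorem concerns one weight. Set
$$
[w]=\sup_R\ \av{w^q}_R\,\av{w^{-p'}}_R^{q/p'} .
$$

\begin{theorem}\label{thmE}
Suppose $1<p<q<\infty$ and $\frac{\al_i}{d_i}=\frac1p-\frac1q$ for all $i$. Let
$$
\Gamma(t)=t^{\left(\frac1{p'}+\frac1q\right)\max\left(1,\frac{p'}q\right)}\log(e+t)^{\frac{n-1}{\min(p',q)}} .
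$$
Then
$$
\|wI_\al f\|_{L^q}\lesssim\Gamma([w])\,\|wf\|_{L^p}.
$$
This is sharp: for every large $t$ there is a weight with $[w]\leqslant t$ for which the best constant is at least $c\,\Gamma(t)$.
\end{theorem}

For $n=1$ this is the theorem of \cite{LMPT}. Iterating that theorem, as in \cite{SW1}, multiplies the power of $[w]$ by $n$. Theorem \ref{thmE} shows that each additional parameter costs only a logarithmic factor, and that this factor cannot be removed.

After the preliminaries we prove Theorem \ref{thmC} and deduce Theorems \ref{thmB}(a) and \ref{thmD}. We then prove Theorem \ref{thmA} and the upper bound in Theorem \ref{thmE}. The last section contains a trace inequality and the examples that give the two sharpness statements.

\section{Preliminaries}

From now on $|x_i|$ denotes the maximum norm on $\R^{d_i}$; any other norm changes only the constants. We let $\N=\{0,1,2,\dots\}$, order multi-indices coordinatewise, and write $|k|=\sum_i k_i$. Implicit constants may depend on the dimensions, the exponents and the Young functions, and in Theorem \ref{thmD} on $w$. We use the convention $0\cdot\infty=0$.

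On $\R^{d_i}$ consider the shifted dyadic grids
$$
\bigl\{2^{-j}\bigl([0,1)^{d_i}+m+(-1)^jt_i\bigr):\ j\in\mathbb Z,\ m\in\mathbb Z^{d_i}\bigr\},\qquad t_i\in\{0,1/3\}^{d_i}.
$$
Every cube $Q$ lies in a cube of side length at most $6\ell(Q)$ from one of these grids \cite{Ler}. For $t=(t_1,\dots,t_n)$, let $\D^t$ be the family of rectangles whose $i$-th factor belongs to the grid with shift $t_i$. Covering each pair $\{x_i,y_i\}$ in this way, we obtain
\begin{equation}\label{disc}
I_\al f\lesssim\sum_t\sum_{R\in\D^t}\ell(R)^\al\av f_R\,\chi_R,\qquad f\geqslant0 .
\end{equation}
For $R\in\D^t$ and $k\in\N^n$, we denote by $R^{(k)}$ the rectangle of $\D^t$ that contains $R$ and has side lengths $2^{k_i}\ell(R_i)$.

We verify sparseness through a theorem of H\"anninen, which builds on work of Dor and Verbitsky.

\begin{theorem}[\cite{Han}]\label{han}
Let $\cS$ be a countable family of rectangles. If $\sum_{R\in\mathcal F}|R|\leqslant\Lambda\,\bigl|\bigcup_{R\in\mathcal F}R\bigr|$ for every finite $\mathcal F\subset\cS$, then $\cS$ is $\Lambda^{-1}$-sparse.
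\end{theorem}

By a Young function we mean a convex increasing bijection $\Phi$ of $[0,\infty)$ such that $\Phi(t)/t$ tends to $0$ at $0$ and to $\infty$ at $\infty$. Its complementary function $\bar\Phi$ satisfies $t\leqslant\Phi^{-1}(t)\bar\Phi^{-1}(t)\leqslant2t$. With
$$
\|f\|_{\Phi,R}=\inf\bigl\{\lambda>0:\av{\Phi(|f|/\lambda)}_R\leqslant1\bigr\},\qquad M_\Phi f(x)=\sup_{R\ni x}\|f\|_{\Phi,R},
$$
we have the H\"older inequality
\begin{equation}\label{holder}
\av{|fg|}_R\leqslant2\|f\|_{\Phi,R}\|g\|_{\bar\Phi,R}.
\end{equation}
The next lemma is proved in \cite{LL} for $d_i=1$. We recall the argument, which does not depend on the $d_i$.

\begin{lemma}\label{orlicz}
If $1<p<\infty$ and $\Phi\in B_p^*$, then $M_\Phi$ is bounded on $L^p(\R^d)$.
\end{lemma}

\begin{proof}
The strong maximal function $Mh(x)=\sup_{R\ni x}\av h_R$ satisfies $|\{Mh>1\}|\lesssim\int h\log(e+h)^{n-1}$ for $h\geqslant0$; see \cite{JMZ,Fava}. Applying this to $2h\chi_{\{h>1/2\}}$, we may restrict the integral to $\{h>1/2\}$. Now $M_\Phi f>\lambda$ implies $M(\Phi(|f|/\lambda))>1$. We integrate against $\lambda^{p-1}d\lambda$ and substitute $t=|f(x)|/\lambda$ to get
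\[
\|M_\Phi f\|_p^p\lesssim\|f\|_p^p\int_{\Phi^{-1}(1/2)}^\infty\frac{\Phi(t)\log(e+\Phi(t))^{n-1}}{t^{p+1}}\,dt.\qedhere
\]
\end{proof}

A weight $w$ belongs to $A_\infty^*$ if $\sup_R\av w_R\av{w^{1-s'}}_R^{s-1}<\infty$ for some $1<s<\infty$. H\"older's inequality then gives
\begin{equation}\label{ainf}
w(R)\lesssim(|R|/|E|)^s\,w(E),\qquad E\subset R,\ |E|>0 .
\end{equation}
The rectangles form a Muckenhoupt basis, so the extrapolation theorem of Cruz-Uribe, Martell and P\'erez applies to them.

\begin{theorem}[\cite{CMP}]\label{extrap}
Suppose a family of pairs $(F,G)$ of non-negative functions satisfies $\int Fw\leqslant C_w\int Gw$ for every $w\in A_\infty^*$, where $C_w$ depends only on the $A_\infty^*$ constants of $w$. Then $\int F^rw\lesssim\int G^rw$ for all $0<r<\infty$ and $w\in A^*_\infty$, whenever the left side is finite.
\end{theorem}

\section{Proof of Theorem \ref{thmC}}

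Fix one of the families $\D=\D^t$. A packing condition tested on single rectangles does not in general imply sparseness, as Carleson's counterexample \cite{Car} shows. It does if there is geometric decay. The proof is an $L^2$ overlap estimate in the spirit of C\'ordoba and Fefferman \cite{CF}.

\begin{lemma}\label{pack}
Let $\cS\subset\D$ and $\varepsilon>0$. Suppose that
\begin{equation}\label{decay}
\sum_{R\in\cS,\ R^{(k)}=P}|R|\leqslant2^{-\varepsilon|k|}|P|\qquad\text{for all }P\in\D,\ k\in\N^n .
\end{equation}
Then $\cS$ is $\Lambda^{-1}$-sparse with $\Lambda=(1-2^{-\varepsilon/2})^{-2n}$.
\end{lemma}

\begin{proof}
Let $\mathcal F\subset\cS$ be finite, and put
$$
V=\sum_{R\in\mathcal F}|R|,\qquad V_k(P)=\sum_{R\in\mathcal F,\ R^{(k)}=P}|R| .
$$
Then $\sum_PV_k(P)=V$ for each $k$. If $R,R'\in\mathcal F$ intersect, then $R_i$ and $R_i'$ are nested for each $i$. Let $P_i$ be the larger of the two and $P=\prod_i P_i$. We have $|R\cap R'|=|R||R'|/|P|$ and $P=R^{(k)}=(R')^{(l)}$ for some $k,l\in\N^n$. Hence
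$$
\int\Bigl(\sum_{R\in\mathcal F}\chi_R\Bigr)^2\leqslant\sum_{k,l\in\N^n}\sum_{P\in\D}\frac{V_k(P)V_l(P)}{|P|}
\leqslant\sum_{k,l\in\N^n}2^{-\varepsilon\max(|k|,|l|)}\,V\leqslant\Lambda V .
$$
In the second step we applied \eqref{decay} to the longer of the two multi-indices and summed the other factor over $P$. By the Cauchy--Schwarz inequality, $V^2\leqslant\Lambda V\,\bigl|\bigcup_{R\in\mathcal F}R\bigr|$. Theorem \ref{han} completes the proof.
\end{proof}

Let $0\leqslant f\in L^1$. We stop on the quantity
$$
a(R)=\ell(R)^{\al/2}\av f_R ,
$$
which carries half of the fractional gain. Define
$$
\cS=\bigl\{R\in\D:\ a(R)>0\text{ and }a(R)\geqslant a(R^{(k)})\text{ for all }k\in\N^n\bigr\}.
$$

We first show that $\cS$ is sparse. Fix $P$ and $k$. If $R\in\cS$ and $R^{(k)}=P$, then
$$
\av f_R\geqslant2^{\al\cdot k/2}\av f_P>0 .
$$
These rectangles are disjoint subsets of $P$, since they have the same side lengths. Multiplying by $|R|$ and summing, we find that their total measure is at most $2^{-\al\cdot k/2}|P|$. So Lemma \ref{pack} applies with $\varepsilon=\frac12\min_i\al_i$.

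Next, let $R\in\D$ with $a(R)>0$. Since $f\in L^1$ and $\al_i/2<d_i$, we have $a(R^{(k)})\to0$ as $|k|\to\infty$. Thus $a$ attains its maximum over the rectangles $R^{(k)}$ at some $P$. This $P$ belongs to $\cS$, and
$$
\ell(R)^\al\av f_R=\ell(R)^{\al/2}a(R)\leqslant\ell(R)^{\al/2}a(P).
$$
The remaining half of the gain sums the rectangles under $P$:
\begin{align*}
\sum_{R\in\D}\ell(R)^\al\av f_R\,\chi_R&\leqslant\sum_{P\in\cS}a(P)\sum_{R\in\D,\ R\subset P}\ell(R)^{\al/2}\chi_R\\
&=\prod_{i=1}^n\frac1{1-2^{-\al_i/2}}\ \sum_{P\in\cS}\ell(P)^\al\av f_P\,\chi_P .
\end{align*}
Together with \eqref{disc}, this proves the theorem. \qed

\section{Proof of Theorems \ref{thmB}(a) and \ref{thmD}}

For Theorem \ref{thmB}(a), by duality and monotone convergence it is enough to estimate $\int I_\al(f\sigma)g\,\omega$ for bounded non-negative $f,g$ of compact support. We apply Theorem \ref{thmC} to $f\sigma\in L^1$, and then use \eqref{holder}, sparseness and Lemma \ref{orlicz}:
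\begin{align*}
\int I_\al(f\sigma)\,g\,\omega&\lesssim\sum_t\sum_{R\in\cS^t}\ell(R)^\al\av{f\sigma}_R\av{g\omega}_R\,|R|\\
&\lesssim\mathcal B\sum_t\sum_{R\in\cS^t}\bigl\|f\sigma^{\frac1p}\bigr\|_{\bar\phi,R}\,\bigl\|g\omega^{\frac1{p'}}\bigr\|_{\bar\psi,R}\,|E_R|\\
&\lesssim\mathcal B\int_{\R^d} M_{\bar\phi}\bigl(f\sigma^{\frac1p}\bigr)\,M_{\bar\psi}\bigl(g\omega^{\frac1{p'}}\bigr)\\
&\lesssim\mathcal B\,\|f\|_{L^p(\sigma)}\|g\|_{L^{p'}(\omega)} .
\end{align*}

For Theorem \ref{thmD} we may likewise assume $0\leqslant f\in L^1$. For every $w\in A^*_\infty$, Theorem \ref{thmC} and \eqref{ainf} give
$$
\int I_\al f\,w\lesssim\sum_t\sum_{R\in\cS^t}\ell(R)^\al\av f_R\,w(E_R)\lesssim\int M_\al f\,w .
$$
Now apply Theorem \ref{extrap} to the pairs $\bigl(\min(I_\al f,j)\chi_{[-j,j]^d},\,M_\al f\bigr)$ and let $j\to\infty$. \qed

\section{Proof of Theorem \ref{thmA}}

For a Borel kernel $L:\R^d\times\R^d\to[0,\infty]$, write
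$$
\|L\|=\sup\iint L(x,y)f(y)g(x)\,d\sigma(y)\,d\omega(x),
$$
the supremum being over $f,g\geqslant0$ with $\|f\|_{L^p(\sigma)}\leqslant1$ and $\|g\|_{L^{q'}(\omega)}\leqslant1$. Then $\cN=\|K\|$ and $\cT=\sup_R\|K_R\|$, where
$$
K_R(x,y)=\frac{\ell(R)^\al}{|R|}s_R(x)s_R(y)
=\prod_{i=1}^n\Bigl[\frac{(\ell_i+|x_i-z_i|)(\ell_i+|y_i-z_i|)}{\ell_i}\Bigr]^{\al_i-d_i}.
$$
Here $z$ is the center of $R$ and $\ell_i=\ell(R_i)$. The $i$-th bracket is at least $|x_i-y_i|$. Therefore $K_R\leqslant K$ and $\cT\leqslant\cN$.

For the converse we use the following form of the Christ--Kiselev argument \cite{CK}. It holds for arbitrary kernels, and so it can be iterated. Put $C_0=\bigl(1-2^{\frac1q-\frac1p}\bigr)^{-1}$.

\begin{lemma}\label{cut}
Let $\rho:\R^d\to\R$ be a Borel function. For $t\in\R$, let $H_t$ be the set of $(x,y)$ such that $t$ lies in the closed interval with endpoints $\rho(x)$ and $\rho(y)$. Then every kernel $L$ satisfies
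$$
\|L\|\leqslant C_0\sup_t\|L\chi_{H_t}\| .
$$
\end{lemma}

\begin{proof}
Fix $f,g$ as in the definition of $\|L\|$, and let $\mu$ be the image of $f^p\,d\sigma$ under $\rho$. We construct families $\mathcal I_j$ of disjoint open intervals with $\mu(I)\leqslant2^{-j}$ for $I\in\mathcal I_j$. Let $\mathcal I_0=\{\R\}$. In each $I\in\mathcal I_j$ choose a median $t_I\in I$, so that both components of $I\setminus\{t_I\}$ have measure at most $\mu(I)/2$. These components form $\mathcal I_{j+1}$.

Follow the points $\rho(x)$ and $\rho(y)$ through this construction. Either there is an interval $I$ containing both of them with $(x,y)\in H_{t_I}$, or they lie in a common interval of $\mathcal I_j$ for every $j$. For fixed $x$, the points $y$ of the second kind have $f^p\,d\sigma$ measure at most $2^{-j}$ for every $j$, so they contribute nothing. With $S=\sup_t\|L\chi_{H_t}\|$, we conclude that
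\begin{align*}
\iint Lfg\,d\sigma\,d\omega&\leqslant S\sum_{j\geqslant0}\sum_{I\in\mathcal I_j}\mu(I)^{\frac1p}\,\|g\chi_{\{\rho\in I\}}\|_{L^{q'}(\omega)}\\
&\leqslant S\sum_{j\geqslant0}\Bigl(\sum_{I\in\mathcal I_j}\mu(I)^{\frac qp}\Bigr)^{\frac1q}
\leqslant S\sum_{j\geqslant0}2^{-j(\frac1p-\frac1q)}=C_0S .\qedhere
\end{align*}
\end{proof}

Apply Lemma \ref{cut} $d$ times in succession, starting from $K$ and taking for $\rho$ each scalar coordinate of $\R^d$. We obtain $\|K\|\leqslant C_0^d\sup_{z\in\R^d}\|K\chi_{H(z)}\|$, where $H(z)$ is the set of $(x,y)$ such that every scalar coordinate of $z$ lies between the corresponding coordinates of $x$ and $y$. On $H(z)$, both $|x_i-z_i|$ and $|y_i-z_i|$ are at most $|x_i-y_i|$.

For fixed $z$, apply the lemma $n$ more times, with $\rho(x)=|x_i-z_i|$ for $i=1,\dots,n$. This gives
\begin{equation}\label{blocks}
\cN\leqslant C_0^{d+n}\sup_{z\in\R^d,\ r\in[0,\infty)^n}\|K\chi_{H(z,r)}\| ,
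\end{equation}
where $H(z,r)$ is the set of $(x,y)$ such that, for all $i$,
\begin{equation}\label{between}
\min(|x_i-z_i|,|y_i-z_i|)\leqslant r_i\leqslant\max(|x_i-z_i|,|y_i-z_i|)\leqslant|x_i-y_i| .
\end{equation}

Fix $z$, $r$ and $\delta>0$, and let $R$ have center $z$ and side lengths $\ell_i=r_i+\delta$. On $H(z,r)$ we have, by \eqref{between},
$$
\frac{(\ell_i+|x_i-z_i|)(\ell_i+|y_i-z_i|)}{\ell_i}\leqslant2(\ell_i+|x_i-y_i|)\leqslant4(\delta+|x_i-y_i|).
$$
So the kernel $\chi_{H(z,r)}\prod_i(\delta+|x_i-y_i|)^{\al_i-d_i}$ is at most $4^dK_R$, and its norm is at most $4^d\cT$. As $\delta\downarrow0$ it increases to $K\chi_{H(z,r)}$. Monotone convergence and \eqref{blocks} give $\cN\leqslant4^dC_0^{d+n}\cT$. \qed

\section{Proof of Theorem \ref{thmE}}

We prove the upper bound here and the sharpness in the next section. Put $\omega=w^q$ and $\sigma=w^{-p'}$, so that the best constant in the theorem is $\cN$. Let
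$$
\beta=\frac1{p'}+\frac1q=1-\frac{\al_i}{d_i},\qquad m=\max\Bigl(\frac q{p'},\frac{p'}q\Bigr),\qquad\kappa=\frac{n-1}{\min(p',q)},
$$
and
$$
A=[w]^{\frac1q}=\sup_R|R|^{-\beta}\omega(R)^{\frac1q}\sigma(R)^{\frac1{p'}}\geqslant1 .
$$
In this notation we must show that
\begin{equation}\label{goal}
\cN\lesssim A^{1+m}\log(e+A)^\kappa .
\end{equation}

We use \eqref{blocks}. If some $r_i$ vanishes then $H(z,r)$ is a null set, so fix $z$ and $r\in(0,\infty)^n$. The set $H(z,r)$ is the union of $2^n$ pieces, indexed by $J\subset\{1,\dots,n\}$, on which
$$
|y_i-z_i|\leqslant r_i\leqslant|x_i-z_i|\quad(i\in J),\qquad|x_i-z_i|\leqslant r_i\leqslant|y_i-z_i|\quad(i\notin J).
$$
Fix $J$. For $k\in\N^J$ and $l\in\N^{J^c}$, let
$$
P_k=\prod_{i\in J}\{|x_i-z_i|\leqslant2^{k_i}r_i\},\qquad Q_l=\prod_{i\notin J}\{|x_i-z_i|\leqslant2^{l_i}r_i\},
$$
an empty product being a point of measure one. By \eqref{between}, on our piece
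$$
K(x,y)\leqslant\prod_{i\in J}|x_i-z_i|^{-\beta d_i}\prod_{i\notin J}|y_i-z_i|^{-\beta d_i}.
$$
The right side has rank one. Splitting into dyadic shells, we see that the norm of the piece is at most a constant times $\|\xi\|_{\ell^q}\|\zeta\|_{\ell^{p'}}$, where
$$
\xi_k=|P_k|^{-\beta}\omega(P_k\times Q_0)^{\frac1q},\qquad\zeta_l=|Q_l|^{-\beta}\sigma(P_0\times Q_l)^{\frac1{p'}} .
$$

To estimate these sequences we introduce
$$
G(k,l)=\sup_{l'\geqslant l}|Q_{l'}|^{-\beta}\sigma(P_k\times Q_{l'})^{\frac1{p'}} .
$$
This function is non-decreasing in $k$ and non-increasing in $l$. Since $\omega(P_k\times Q_l)\leqslant\omega(P_k\times Q_{l'})$ for $l'\geqslant l$, the definition of $A$ shows that $0<G<\infty$ and
\begin{equation}\label{G}
|Q_l|^{-\beta}\sigma(P_k\times Q_l)^{\frac1{p'}}\leqslant G(k,l),\qquad|P_k|^{-\beta}\omega(P_k\times Q_l)^{\frac1q}\leqslant\frac A{G(k,l)} .
\end{equation}
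In particular,
\begin{equation}\label{flat}
\xi_k\zeta_l\leqslant A\,\frac{G(0,l)}{G(k,0)}\leqslant A .
\end{equation}
The next lemma says that $G$ cannot be nearly constant on a large box of indices. Write $\pi(k)=\prod_i(1+k_i)$.

\begin{lemma}\label{box}
If $k^-\leqslant k^+$ and $l^-\leqslant l^+$, then
$$
\frac{G(k^-,l^+)}{G(k^+,l^-)}\lesssim A\,\pi(k^+-k^-)^{-\frac1{p'}}\,\pi(l^+-l^-)^{-\frac1q}.
$$
\end{lemma}

\begin{proof}
There are $a=\pi(k^+-k^-)$ indices $k$ with $k^-\leqslant k\leqslant k^+$, and $b=\pi(l^+-l^-)$ indices $l$ with $l^-\leqslant l\leqslant l^+$. Let $E_{k,l}\subset P_k\times Q_l$ be obtained by removing from each of the $n$ factors the concentric closed cube of half the side length. These sets are pairwise disjoint, and $|E_{k,l}|\geqslant2^{-n}|P_k||Q_l|$. Summing over the $ab$ pairs $(k,l)$, we get
$$
\sum_{k,l}\Bigl(\frac{b\,\omega(E_{k,l})}{\omega(P_k\times Q_{l^+})}+\frac{a\,\sigma(E_{k,l})}{\sigma(P_{k^+}\times Q_l)}\Bigr)\leqslant2ab .
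$$
Choose a pair for which the summand is at most $2$. By H\"older's inequality, $|E_{k,l}|^\beta\leqslant\omega(E_{k,l})^{1/q}\sigma(E_{k,l})^{1/p'}$. Using \eqref{G} and the monotonicity of $G$, we obtain
\begin{align*}
a^{\frac1{p'}}b^{\frac1q}&\lesssim|P_k|^{-\beta}\omega(P_k\times Q_{l^+})^{\frac1q}\ |Q_l|^{-\beta}\sigma(P_{k^+}\times Q_l)^{\frac1{p'}}\\
&\leqslant A\,\frac{G(k^+,l)}{G(k,l^+)}\leqslant A\,\frac{G(k^+,l^-)}{G(k^-,l^+)} .\qedhere
\end{align*}
\end{proof}

Fix an integer $N>m$. Given $k$ and $l$, join $(0,l)$ to $(k,0)$ by the points
$$
(k^j,l^j)=\bigl(\lfloor jk/N\rfloor,\lfloor(N-j)l/N\rfloor\bigr),\qquad0\leqslant j\leqslant N,
$$
with integer parts taken coordinatewise. Then $\pi(k^{j+1}-k^j)\geqslant N^{-n}\pi(k)$ and $\pi(l^j-l^{j+1})\geqslant N^{-n}\pi(l)$. We apply Lemma \ref{box} to each ratio $G(k^j,l^j)/G(k^{j+1},l^{j+1})$ and multiply. By \eqref{flat},
\begin{equation}\label{tail}
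\xi_k\zeta_l\lesssim A^{1+N}\,\pi(k)^{-\frac N{p'}}\,\pi(l)^{-\frac Nq}.
\end{equation}

Let $\xi^*=\sup_k\xi_k$ and $\zeta^*=\sup_l\zeta_l$, and define $a,b\geqslant1$ by
$$
\sup_k\xi_k\,\pi(k)^{\frac N{p'}}=\xi^*a^{\frac N{p'}},\qquad\sup_l\zeta_l\,\pi(l)^{\frac Nq}=\zeta^*b^{\frac Nq}.
$$
All these suprema are finite by \eqref{tail}, because the sequences are positive. With $X=a^{1/p'}b^{1/q}$, the estimates \eqref{flat} and \eqref{tail} say that
$$
\xi^*\zeta^*\lesssim A\min\bigl(1,(A/X)^N\bigr).
$$

For $t\geqslant1$, the number of $k\in\N^J$ with $\pi(k)\leqslant t$ is $O\bigl(t\log(e+t)^{(|J|-1)_+}\bigr)$. Since $\xi_k\leqslant\xi^*\min(1,a/\pi(k))^{N/p'}$ and $Nq/p'>1$, summation over dyadic ranges of $\pi(k)/a$ gives the first of the following bounds. The second follows in the same way from $Np'/q>1$:
$$
\|\xi\|_{\ell^q}^q\lesssim(\xi^*)^q\,a\log(e+a)^{(|J|-1)_+},\qquad
\|\zeta\|_{\ell^{p'}}^{p'}\lesssim(\zeta^*)^{p'}\,b\log(e+b)^{(|J^c|-1)_+}.
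$$
Finally, $a^{1/q}b^{1/p'}\leqslant X^m$ and $(|J|-1)_++(|J^c|-1)_+\leqslant n-1$. As $N>m$, we conclude that
$$
\|\xi\|_{\ell^q}\|\zeta\|_{\ell^{p'}}\lesssim A\min\bigl(1,(A/X)^N\bigr)X^m\log(e+X)^\kappa\lesssim A^{1+m}\log(e+A)^\kappa .
$$
This proves \eqref{goal}. \qed

\section{Applications and examples}

Taking $\sigma=1$ and the functions \eqref{logs} in Theorem \ref{thmB}(a), we obtain an $n$-parameter version of the trace inequality of Chang, Wilson and Wolff \cite{CWW} and P\'erez \cite{Per}.

\begin{cor}
Suppose $1<p<\infty$, $\delta>0$ and $\Phi(t)=t\log(e+t)^{n(p-1)+\delta}$. Then every weight $u$ satisfies
$$
\int_{\R^d}|I_\al f|^p\,u\lesssim\Bigl(\sup_R\ \ell(R)^{p\al}\|u\|_{\Phi,R}\Bigr)\int_{\R^d}|f|^p .
$$
\end{cor}

Both sharpness statements come from testing the dual of \eqref{main} on $R_0=[-1,1]^d$. Write
$$
\theta_i=\frac{\al_i}{d_i},\qquad t_i=t_i(x)=\max(1,|x_i|)^{d_i},\qquad T=t_1\cdots t_n .
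$$
Since $K(x,y)\gtrsim\prod_it_i^{\theta_i-1}$ for $y\in R_0$, we have
\begin{equation}\label{test}
\cN^{p'}\gtrsim\omega(R_0)^{\frac{p'}q}\int_{\R^d}\prod_{i=1}^nt_i^{(\theta_i-1)p'}\,\sigma(x)\,dx .
\end{equation}
On the region where all $|x_i|>1$, the map $x\mapsto(t_1,\dots,t_n)$ takes $dx$ to $2^d\,dt_1\cdots dt_n$.

\begin{proof}[Proof of Theorem \ref{thmB}(b)]
Duality exchanges $(p,\omega,\psi)$ with $(p',\sigma,\phi)$, so it is enough to treat $\psi$. For $t\in[1,\infty)^n$ let
$$
F(t)=\frac{t_1^{\theta_1}\cdots t_n^{\theta_n}}{\psi^{-1}(t_1\cdots t_n)} .
$$
The growth hypothesis gives $F(\tau)\lesssim F(t)$ whenever $\tau\geqslant t$. Take $\omega=\chi_{R_0}$ and $\sigma(x)=F(t(x))^{-p'}$.

Let $R$ be a rectangle with $|R\cap R_0|>0$, and put $\tau_i=(1+\ell(R_i))^{d_i}$. Then $t(x)\leqslant\tau$ for $x\in R$, and $|R|/|R\cap R_0|\gtrsim\tau_1\cdots\tau_n$. As $\psi^{-1}$ is concave,
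$$
\ell(R)^\al\bigl\|\omega^{\frac1p}\bigr\|_{\psi,R}=\frac{\ell(R)^\al}{\psi^{-1}(|R|/|R\cap R_0|)}\lesssim F(\tau)\lesssim\inf_{x\in R}\sigma(x)^{-\frac1{p'}} .
$$
Hence $\mathcal B<\infty$, whatever $\phi$ is.

On the other hand, \eqref{test}, the inequality $\psi^{-1}(T)/T\geqslant1/\bar\psi^{-1}(T)$ and Fubini's theorem give
\begin{align*}
\cN^{p'}&\gtrsim\int_{(1,\infty)^n}\frac{dt_1\cdots dt_n}{\bar\psi^{-1}(T)^{p'}}
\approx\int_1^\infty\frac{(\log T)^{n-1}}{\bar\psi^{-1}(T)^{p'}}\,dT\\
&=p'\int_{\bar\psi^{-1}(1)}^\infty\Bigl(\int_1^{\bar\psi(s)}(\log T)^{n-1}\,dT\Bigr)\frac{ds}{s^{p'+1}} .
\end{align*}
For large $s$ the inner integral is comparable to $\bar\psi(s)\log(e+\bar\psi(s))^{n-1}$. Since $\bar\psi\notin B^*_{p'}$, we get $\cN=\infty$.
\end{proof}

\begin{proof}[Sharpness in Theorem \ref{thmE}]
Replacing $(p,q,w)$ by $(q',p',1/w)$ leaves $\cN$, $A$, $m$ and $\kappa$ unchanged. So we may assume $q\geqslant p'$, in which case $\Gamma(t)=t^\beta\log(e+t)^{(n-1)/p'}$.

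We build the weight by a Rubio de Francia type series. Let $h_0=\chi_{[0,1]}$ and $h_{j+1}(t)=\frac1t\int_0^th_j$. These functions are non-increasing and equal to $1$ on $[0,1]$, and $h_j\leqslant h_{j+1}$. For $t>1$ and $j\geqslant1$,
$$
h_j(t)=\frac1t\sum_{\nu<j}\frac{(\log t)^\nu}{\nu!}\leqslant\frac{(1+\log t)^{j-1}}t .
$$
For small $\varepsilon>0$ define
$$
\omega(x)=\sum_{j\geqslant0}\varepsilon^j\prod_{i=1}^nh_j(|x_i|^{d_i}),\qquad w=\omega^{\frac1q}.
$$

The average of $h_j(|\cdot|^{d_i})$ over a cube $Q\ni x_i$ is at most
$$
h_{j+1}\bigl((|x_i|/4)^{d_i}\bigr)\leqslant4^{d_i}h_{j+1}(|x_i|^{d_i}).
$$
Indeed, if $\ell(Q)\geqslant|x_i|/2$ we compare $Q$ with the cube of the same size centered at the origin. Otherwise every $y_i\in Q$ satisfies $|y_i|\geqslant|x_i|/2$. It follows that $\av\omega_R\leqslant4^d\varepsilon^{-1}\omega(x)$ for $x\in R$, and so $[w]\leqslant4^d/\varepsilon$.

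Let $\Omega$ be the set where all $t_i>1$ and $\prod_i(1+\log t_i)\leqslant1/(2\varepsilon)$. There the term $j=0$ vanishes and $\omega\leqslant2\varepsilon/T$. Hence $\sigma=\omega^{-p'/q}\gtrsim(T/\varepsilon)^{p'/q}$ on $\Omega$. Since $\omega(R_0)\geqslant1$ and $(1-\theta_i)p'=\beta p'=1+p'/q$, estimate \eqref{test} yields
$$
\cN^{p'}\gtrsim\varepsilon^{-\frac{p'}q}\int_\Omega\frac{dt_1\cdots dt_n}{t_1\cdots t_n}\approx\varepsilon^{-\frac{p'}q-1}\Bigl(\log\frac1\varepsilon\Bigr)^{n-1}.
$$
Thus $\cN\gtrsim\Gamma(4^d/\varepsilon)$, as required.
\end{proof}

We close with an example, of the kind used in \cite{SW1}, that shows the role of the tails in Theorem \ref{thmA}. Let $n=2$, $d_1=d_2=1$, $\al_1=\al_2$, and take $\sigma=\delta_0$ and $\omega=\sum_{j\geqslant1}\delta_{(2^j,2^{-j})}$. A rectangle that contains the origin and $N\geqslant1$ atoms of $\omega$ has area at least $2^{N-1}$. Therefore
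$$
\sup_R\ |R|^{\al_1-1}\omega(R)^{\frac1q}\sigma(R)^{\frac1{p'}}<\infty .
$$
Nevertheless \eqref{main} fails, because $I_\al\sigma=1$ at every atom of $\omega$. The condition with tails detects this: letting $R$ shrink to the origin gives $\cT\geqslant\|K(\cdot,0)\|_{L^q(\omega)}=\infty$.

\end{document}
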